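# Exact critical exponents for Yang–Mills random connections at large area

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the holomorphic sections of the $\mathsf{SU}(N)$ Yang–Mills random connection on the plane, for every $N\ge2$. We prove that the complex gauge transformation which flattens the connection on a disc of radius $R$ has singular values $R^{(N+1-2j)/(2N)+o(1)}$. We also prove that the propagator of massless quarks has singular values $|x-y|^{-(2j-1)/N+o(1)}$, uniformly in the volume.

These are the typical exponents of the $\mathsf{SL}(N,\mathbb C)/\mathsf{SU}(N)$ Wess–Zumino–Witten model, which physicists expect to govern this regime. The proof rests on a new gauge, in which Hecke modifications are seen to preserve the measure class of the field.

## 1. Introduction

Atiyah and Bott [AB] showed that a unitary connection $A$ on a Riemann surface can be read in two ways: through its holonomies, or as a holomorphic structure $\bar\partial_A$. The Yang–Mills measure was first built from the former point of view [Dr, Se, Le]. It has since been realized as a random distribution, on the torus [Ch, CS], on the square [CKM] and on compact surfaces [CDGRT, DN1], so the second point of view is now available as well.

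The measure has one parameter, the area. At small area it concentrates on flat connections and converges to the Atiyah–Bott–Goldman volume. This goes back to Witten [Wi] and Forman [Fo], and was recently established at the level of connections by Dang and Nohra [DN2].

At large area, the holonomy of a macroscopic simple loop is nearly Haar distributed and reveals little. The holomorphic structure is expected to become *critical*. Formally, the measure tends to Lebesgue measure on connections modulo gauge, which Gawędzki–Kupiainen [GK] and Karabali–Nair [KN] identify with the $\mathsf{SL}(N,\mathbb C)/\mathsf{SU}(N)$ Wess–Zumino–Witten (WZW) model at level $-2N$. The same model describes Dirac fermions in a strong non-abelian random potential, a standard example of disordered criticality [NTW, MCW, Ca, BCKT].

Its conformal weights predict that a holomorphic section $\psi$, normalized on the boundary of a disc of radius $R$, satisfies
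$$\mathbb E|\psi(0)|^{2q}\approx R^{\,q(N-1)(N+q)/N^2}.\tag{1.1}$$
The slope at $q=0$ gives the typical size $R^{(N-1)/(2N)}$. These derivations rely on formal functional integrals. On the mathematical side, the closest work we know is Pickrell's study of invariant measures on loop groups [Pi]. We know of no published proof of any of these exponents for the Yang–Mills measure.

Our contributions are the following.

1. **A gauge adapted to holomorphic sections.** In this gauge the field solves a first-order stochastic PDE in the radial variable, and its law on a circle is equivalent to a Gaussian measure.
2. **All $N$ typical growth exponents of holomorphic sections.** They form the barycentre of the Weyl alcove, as the WZW model predicts.
3. **The decay of the massless quark propagator.** Its norm is $|x-y|^{-1/N+o(1)}$, whereas the free propagator decays like $|x-y|^{-1}$.

Our results concern typical values on flat discs. We do not prove (1.1) for $q\neq0$, nor convergence to the WZW model.

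Several tools are borrowed. Hecke modifications and their relation to loop groups and 't Hooft operators are classical [PS, KW]. We solve the stochastic PDE by the method of Da Prato–Debussche [DD], and compare laws in the spirit of the time-shifted Girsanov method [MRS]. The sampling step of Section 5 is that of Vapnik–Chervonenkis [VC].

## 2. Main results

Fix $N\ge2$ and an invariant inner product on $\mathfrak{su}(N)$. Constants depend only on these data. The *Yang–Mills law* on $\mathbb C$ is the law on holonomies of based loops under which, for each planar graph and spanning tree, the lassos around the bounded faces are independent, with the heat kernel law at time the area of the face [Dr, Le].

We write $D_R=\{|z|<R\}$, and $D(x)$ for the unit disc centred at $x$. By scaling, $R\to\infty$ is the large-area limit on a fixed disc.

### 2.1. A gauge adapted to holomorphic sections

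A distributional $\mathfrak{su}(N)$-valued $1$-form $A$ is *regular* in a chart if it is a limit of continuous forms whose primitives along the coordinate lines converge in $C^{3/4}$, locally uniformly in the line. Parallel transport $dU=-AU$ along these lines, and multiplication of $A$ by $C^{3/4}$ functions, are then defined in Young's sense.

A *version* of the Yang–Mills connection is a random form, regular in the Cartesian chart outside at most one fixed point, whose holonomies along rectilinear loops have the Yang–Mills law. A *holomorphic frame* is a continuous map $g$ to $\mathsf{GL}(N,\mathbb C)$, locally $C^{3/4}$ outside that point, solving $\bar\partial g+A^{0,1}g=0$ there.

Choose a centre $o$ and write $z=o+e^{t+i\theta}$. For a traceless Hermitian distribution $M=\sum M^{(n)}e^{in\theta}$, set
$$M_+=\tfrac12M^{(0)}+\sum_{n>0}M^{(n)}e^{in\theta},\qquad M_-=M_+^*,\qquad \Lambda=|\partial_\theta|.$$
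Let $W/2i$ be a standard cylindrical Brownian motion on $L^2(\mathbb R/2\pi\mathbb Z;\mathfrak{su}(N))$. Consider
$$dM=-\big(\Lambda M+[M_+,M_-]\big)dt+e^t\,dW,\qquad M_{-\infty}=0,\tag{2.1}$$
$$A=\tfrac12(M_+-M_-)\,dt+\tfrac1{2i}M\,d\theta.\tag{2.2}$$

**Theorem 2.1 (The Hardy gauge).** *Equation (2.1) has a global solution. The form (2.2) is a version of the Yang–Mills connection, and it has a holomorphic frame on every disc. The law of $M_0$ is equivalent to its Gaussian law in the absence of the commutator term.*

Versions with free field regularity were already known [Ch, CS, CKM]. What matters here is the radial Markov structure and the last assertion.

### 2.2. The growth of holomorphic sections

Let $g_R$ be a holomorphic frame on $\overline{D_R}$ which is unitary on $\partial D_R$. It is unique up to a constant unitary matrix. It is the complex gauge transformation which flattens $A$ in Donaldson's Dirichlet problem [Do].

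Write $\sigma_1\ge\dots\ge\sigma_N$ for singular values, and put $c=1/(2000N)$. The laws below do not depend on the version.

**Theorem 2.2.** *As $R\to\infty$, uniformly in $x\in D_{R/2}$,*
$$\mathbb P\Big[\max_j\Big|\log\sigma_j\big(g_R(x)\big)-\frac{N+1-2j}{2N}\log R\Big|>(\log R)^{1-c}\Big]\longrightarrow0.$$

Non-commutativity is essential. For the group $\mathsf U(1)$, the variable $\log|g_R(0)|$ is Gaussian with variance of order $R^2$, and there is no power law.

### 2.3. The massless quark propagator

Set
$$S_R(x,y)=\frac{g_R(x)\,g_R(y)^{-1}}{\pi(x-y)}.$$
This is the block inverting $\bar\partial_A$ in the Green function of the massless Dirac operator, with the bag condition $\psi_-=ie^{i\theta}\psi_+$ on $\partial D_R$. Indeed, the substitution $\psi_+=g_R\varphi_+$, $\psi_-=(g_R^*)^{-1}\varphi_-$ gives the free equation with the same boundary condition.

**Theorem 2.3.** *Let $a>0$. As $r=|x-y|\to\infty$, uniformly in $R\ge r^{1+a}$ and $x,y\in D_{R/2}$,*
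$$\mathbb P\Big[\max_j\Big|\log\sigma_j\big(S_R(x,y)\big)+\frac{2j-1}{N}\log r\Big|>(\log r)^{1-c}\Big]\longrightarrow0.$$

Since $R$ has no upper bound, the same exponents hold for every infinite-volume limit in law. For $\mathsf{SU}(3)$ the three singular values decay like $r^{-1/3}$, $r^{-1}$ and $r^{-5/3}$.

### 2.4. Organization of the paper

Section 3 proves Theorem 2.1, with the analytic estimates deferred to Appendix A. Section 4 shows that, after a local reweighting, Hecke modifications at a finite set $\mathcal S$ generate a measure-preserving action of $(\mathbb Z/N)^{\mathcal S}$. This identifies the mean exponents.

Concentration around the mean takes two further steps. Section 5 shows that the effect of a modification is almost monotone in its distance to the point of observation, and hence almost Lipschitz in the logarithm of that distance. Section 6 concludes from the fact that a Lipschitz path of commuting operators of order $N$ is constant.

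## 3. The Yang–Mills random connection in the Hardy gauge

Put $\kappa=1/20$ and $Z_t=\int_{-\infty}^te^{-(t-s)\Lambda}e^s\,dW_s$. A superscript $\varepsilon$ means that $W$ is replaced by $e^{-\varepsilon\Lambda}W$. The following is proved in Appendix A.

**Proposition 3.1.**

1. *The solutions $M^\varepsilon=Z^\varepsilon+v^\varepsilon$ of (2.1) converge in probability to an adapted process $M=Z+v$. Locally uniformly in $t$, we have $Z^\varepsilon\to Z$ in $C^{-\kappa}$ and $v^\varepsilon\to v$ in $H^{3/4}$. Moreover $\|M_t\|_{C^{-\kappa}}=O(e^{t/2})$ as $t\to-\infty$, and the law of $M$ is invariant under conjugation by $\mathsf U(N)$.*
2. *Away from $o$, the forms $A^\varepsilon$ converge to $A$ in the sense of regular forms, in every smooth chart. Parallel transport along a segment is the limit in probability of the transports along polar staircases approximating it.*
3. *The laws of $M_0$ and $Z_0$ are equivalent.*

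### 3.1. Identification of the holonomies

For (2.2), a direct computation gives
$$A_t+iA_\theta=M_+,\qquad 2i\,F_{t\theta}=\partial_tM+\Lambda M+[M_+,M_-].\tag{3.1}$$
Thus (2.1) says that the curvature is a white noise.

Fix $s$. For $t\ge s$ and $\theta\in[0,2\pi]$, let $U_t(\theta)$ be the transport along the ray from $(s,\theta)$ to $(t,\theta)$, and $P_t(\theta)$ the transport along the arc from $(t,0)$ to $(t,\theta)$. The holonomy of a polar rectangle is
$$V_t(\theta)=P_s(\theta)^{-1}U_t(\theta)^{-1}P_t(\theta)U_t(0).$$

**Lemma 3.2.** *We have $dV_t(\theta)=-V_t(\theta)\circ d\beta_t(\theta)$, where $\beta$ is an $\mathfrak{su}(N)$-valued Brownian sheet with bracket $\min(\theta,\theta')e^{2t}dt$. In particular $V$ is independent of the past before time $s$.*

*Proof.* Put $O_t(\theta)=P_t(\theta)U_t(0)$. For $\varepsilon>0$ the fields are smooth in $\theta$. The Stratonovich chain rule and (3.1) give the equation for $V^\varepsilon$, with
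$$d\beta^\varepsilon_t(\theta)=\frac{e^t}{2i}\int_0^\theta \mathrm{Ad}\big(O^\varepsilon_t(\theta')^{-1}\big)\circ dW^\varepsilon_t(\theta')\,d\theta'.$$
The martingale part of $(O^\varepsilon)^{-1}dO^\varepsilon$ is that of $-d\beta^\varepsilon$. The Itô correction to $\beta^\varepsilon$ is therefore a constant times
$$e^{2t}dt\iint_{0<\theta''<\theta'<\theta}\sum_a\big[\mathrm{Ad}(O^\varepsilon_t(\theta'')^{-1})t_a,\ \mathrm{Ad}(O^\varepsilon_t(\theta')^{-1})t_a\big]\,p_{2\varepsilon}(\theta'-\theta''),$$
where $(t_a)$ is an orthonormal basis and $p$ is the Poisson kernel. The bracket vanishes on the diagonal and $O^\varepsilon\to O$ locally uniformly, so the correction tends to zero.

The Itô integrals converge to the integral against $dW$. Since $\mathrm{Ad}(O^{-1})$ is orthogonal and adapted, Lévy's theorem identifies this limit as the stated Brownian sheet. We pass to the limit in the Itô form of the equation. ∎

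For $\theta_1<\theta_2<\cdots$, the processes $V_t(\theta_{i+1})V_t(\theta_i)^{-1}$ are driven by $\mathrm{Ad}(V_t(\theta_i))\,d(\beta(\theta_{i+1})-\beta(\theta_i))$. They are thus independent Brownian motions on $\mathsf{SU}(N)$, timed by the area swept. They are the lassos of one ring of a polar grid. Also $P_t(2\pi)\to1$ as $t\to-\infty$. So loops in polar grids have the Yang–Mills law.

Under that law too, staircase holonomies converge, since the discrepancy is a product of independent lassos of vanishing total area. By Proposition 3.1(2), $A$ is a version.

### 3.2. The holomorphic bundle

**𝒫1. Frames.** Take $o=0$ and extend $M_+(t,\cdot)$ holomorphically to the unit disc. For $T\in\mathbb R$ and $|z|\le e^t\le e^T$, solve
$$\partial_t\Phi^T_t(z)=-M_+(t,ze^{-t})\,\Phi_t^T(z),\qquad\Phi^T_T=1.$$
Locally in $t$, the function $M_+(t,\zeta)$ and its derivative are $O((1-|\zeta|)^{-\kappa})$ and $O((1-|\zeta|)^{-1-\kappa})$. Hence $g^T(z)=\Phi^T_{\log|z|}(z)$ is $C^{1-\kappa}$ away from $0$. It is continuous at $0$ by the decay of $M$.

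By (3.1) it is a holomorphic frame, first for $\varepsilon>0$ and then in the limit. It has determinant $1$, and equals $1$ on $|z|=e^T$. This completes the proof of Theorem 2.1.

Let $E$ be the resulting Hermitian holomorphic bundle. A *Wiener–Hopf frame* of a disc is a holomorphic frame which is orthonormal on the boundary. We use the classical factorization theorem [CG]: a Hölder continuous positive matrix function on a circle equals $\Phi^*\Phi$, where $\Phi$ is holomorphic, invertible and Hölder up to the boundary, and $\Phi$ is unique up to a constant unitary factor on the left. So Wiener–Hopf frames exist and form a $\mathsf U(N)$-orbit.

The Gram matrix $H=(g^0)^*g^0$ on the unit disc determines $M_0$. Indeed, two processes with the same $H$ satisfy $\Phi'_t=c_t\Phi_t$, with $c_t$ unitary and $c_0=1$. Then
$$M'_+(t,0)=c_tM_+(t,0)c_t^{-1}-\dot c_tc_t^{-1}.$$
The last term is anti-Hermitian and the others are Hermitian, so $c_t=1$.

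**𝒫2. The bundle depends only on the holonomies.**

**Lemma 3.3.** *Let $A,A'$ be regular in a chart, with holomorphic frames $g,g'$. Suppose that a $\mathsf U(N)$-valued function $u$ intertwines their parallel transports along all coordinate segments. Then $g^{-1}ug'$ is holomorphic.*

*Proof.* The intertwining relation shows that $u\in C^{3/4}$, and that $du=uA'-Au$ on each coordinate line. Young products taken along lines agree with those taken in the plane, since both are limits of the same continuous approximations. So the identity holds between distributions, and the Leibniz rule gives $\bar\partial(g^{-1}ug')=0$. ∎

Two versions can be coupled to have the same holonomies on rational rectilinear loops. Comparing transports from the base point defines such a $u$, which extends by continuity. The exceptional points are removable, because $g^{-1}ug'$ and its inverse are bounded near them.

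Hence the law of $E$, up to isomorphism, depends neither on the version nor on the centre. The same argument shows that the restriction of $E$ to a disc is a function of the holonomies in that disc. Restrictions to disjoint discs are therefore independent.

For each point $x$ under consideration, choose a Wiener–Hopf frame $e_x$ of $D(x)$, uniformly and independently given $E$. Let $H_x$ be its Gram matrix. By conjugation invariance, $(E,e_x)$ has the law of $(E,g^0)$ for the process centred at $x$. So $H_x$ determines a variable $M^x$ with the law $\mu$ of $M_0$. For points at mutual distance at least $3$, the $H_x$ are independent and identically distributed up to translation.

## 4. Hecke modifications

### 4.1. An exact symmetry

Let $k(\zeta)$ be the matrix which sends the $j$-th basis vector to the $(j+1)$-th for $j<N$, and the last one to $\zeta$ times the first. Then $k(\zeta)^N=\zeta$. Put
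$$\hat k(\theta)=e^{-i\theta/N}k(e^{i\theta}),\qquad \Theta M=\hat k^{-1}M\hat k+2i\,\hat k^{-1}\partial_\theta\hat k.$$
Since $\hat k^N=1$, the map $\Theta$ has order $N$.

**Lemma 4.1.** *There is a bounded, almost everywhere positive function $\varrho$ such that $\varrho\mu$ is a $\Theta$-invariant probability measure.*

*Proof.* The Fourier modes of $Z_0$ are independent, with variances proportional to $(1+|n|)^{-1}$. The map $\Theta$ permutes matrix entries, shifts Fourier indices by at most one, and adds a constant. The ratios of variances are $1+O(1/(1+|n|))$, so Kakutani's theorem shows that $\Theta$ preserves the measure class of $Z_0$. By Proposition 3.1(3) it preserves that of $\mu$. Normalize $\min_j d(\Theta^j_*\mu)/d\mu$. ∎

Let $R\ge12$. A *set of sites* is a finite set $\mathcal S\subset D_{3R/4}$ with mutual distances at least $3$. Put
$$\varrho_x=\varrho(M^x),\qquad \mathbb P_{\mathcal S}=\prod_{x\in\mathcal S}\varrho_x\cdot\mathbb P.$$
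This is a probability measure. All estimates below are uniform in $R$ and $\mathcal S$.

**𝒫3. The modified bundles.** For $n\in\mathbb N^{\mathcal S}$, let $E^n$ be the subsheaf of $E$ spanned on each $D(x)$ by $e_xk(z-x)^{n_x}$, and equal to $E$ elsewhere. Write $g_R=e_xT_x$ on $D(x)$, so that $|\det T_x|=1$. Let
$$b_x(z)=\frac{R(z-x)}{R^2-\bar xz}.$$
Then $E^n$ has a Wiener–Hopf frame $g_RB_n$ on $D_R$. Here $B_n$ is a product of factors $1-\pi+b_x\pi$, with $n_x$ factors for each $x$ and each $\pi$ a rank one orthogonal projection. The transition matrices
$$T_x^n(z)=k(z-x)^{-n_x}\,T_x(z)\,B_n(z)$$
are holomorphic and invertible on $D(x)$. This follows by induction: to increase $n_x$ by one, take for $\pi$ the projection on the adjoint of the first row of $T^n_x(x)$.

Define $h(x,y)=-\log|b_y(x)|$ for $x\ne y$, and $h(x,x)=-\log|b_x'(x)|$. Then
$$h(x,y)=\log\frac{R}{\max(1,|x-y|)}+O(1),\qquad \log|\det T^n_x(x)|=-\sum_yn_y\,h(x,y).\tag{4.1}$$
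Let $Q_x(n)=T^n_x(x)/|\det T_x^n(x)|^{1/N}$.

**Proposition 4.2.** *The array $\big(Q_x(n)Q_x(n)^*\big)_{x,n}$ is $N$-periodic in each coordinate of $n$. Its law under $\mathbb P_{\mathcal S}$ is invariant under translations of $n$.*

*Proof.* Let $1_x$ be the unit vector at $x$. Adding $N1_x$ to $n$ multiplies the subsheaf by $z-x$, and hence all transition matrices by scalars. This gives periodicity.

Fix $x$, and represent $(E,e_x)$ by the process $M$ centred at $x$, reweighted by $\varrho(M_0)$. Take $s=0$ in Lemma 3.2. The process $V$ is independent of $M_0$, and its law is conjugation invariant. By Lemma 4.1, we can construct a copy $M'$ of the reweighted process with
$$M'_0=\Theta M_0,\qquad V'=\hat k(0)^{-1}V\hat k(0).$$
Then $P'_0(\theta)V_t'(\theta)=\hat k(\theta)^{-1}P_0(\theta)V_t(\theta)\hat k(0)$. It follows that
$$u(t,\theta)=U_t(\theta)\,\hat k(\theta)\,U_t'(\theta)^{-1}$$
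intertwines the transports of $A'$ and $A$ along all rays and arcs outside $D(x)$. Its monodromy in $\theta$ is $e^{-2\pi i/N}$.

By Lemma 3.3, $\iota=(z-x)^{1/N}u$ is a single-valued holomorphic isomorphism $E'\to E$ outside $D(x)$. It multiplies norms by $|z-x|^{1/N}$. On $\partial D(x)$ it sends $e'_x$ to $e_xk(z-x)$. By Morera's theorem it extends to an isomorphism $E'\to E^{1_x}$.

Take $y\neq x$. The map $\iota$ sends Wiener–Hopf frames of $E'$ on $D(y)$ to those of $E$, multiplied by a branch of $(z-x)^{1/N}$. Choose $e'_y$ to correspond to $e_y$. It is then uniformly distributed, and $H'_y=H_y$. So the weights $\varrho_y$ of the two copies agree.

Finally, $\iota$ identifies $(E')^n$ with $E^{n+1_x}$. It matches their Wiener–Hopf frames on $D_R$ up to a scalar holomorphic function without zeros and a constant unitary matrix. Hence the array of $E'$ is the translate by $1_x$ of the array of $E$. ∎

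We thus have commuting isometries $\tau_x$ of order $N$, acting on functions of the array by $\tau_xF(n)=F(n+1_x)$. When $n$ is omitted, it is $0$. We shall use twice the following observation. If $\tau$ is a product of the $\tau_x$, then
$$\sum_{j<N}\tau^jF=0\quad\Longrightarrow\quad\|F\|_p\le N\|F^+\|_p.\tag{4.2}$$
Indeed, $|F|\le\sum_{j<N}\tau^jF^+$.

### 4.2. Identities in the Hardy space

Let $\mathcal H$ be the Hardy space of $\mathbb C^N$-valued functions on $D_R$, normed by the mean square on the boundary. Let $\mathcal H_n=B_n\mathcal H$ and
$$K_xf=(1-|x|^2/R^2)^{1/2}f(x).$$
Then $K_xK_x^*=1$, and $K_yK_x^*$ is a scalar of modulus at most $1$.

On $\mathcal H_n$, consider the functional sending $B_nf$ to the first coordinate of $T^n_x(x)K_xf$. Its kernel is $\mathcal H_{n+1_x}$. For $n_x=j<N$, it is the restriction of $\lambda_{x,j}$, the $(j+1)$-th row of $Q_xK_x$. Let $a_x(n)$ be the logarithm of its norm, and put
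$$Y_x=\log|\text{first row of }Q_x|-\frac{N-1}{2N}h(x,x),\qquad \eta_x=\log\frac{\|Q_x\|}{|\text{first row of }Q_x|}.$$
By (4.1),
$$a_x(n)=Y_x(n)+\frac{N-1}{2N}h(x,x)-\frac1N\sum_yn_y\,h(x,y).\tag{4.3}$$

**𝒫4. Volumes.** Let $w_j$ be the norm of the exterior product of the first $j$ rows of $Q_x$. Gram–Schmidt gives $\log w_j=\sum_{i<j}a_x(i1_x)$, that is,
$$\log w_j=\sum_{i<j}\tau_x^iY_x+\frac{j(N-j)}{2N}h(x,x).\qquad\text{In particular }\sum_{i<N}\tau_x^iY_x=0.\tag{4.4}$$

For $x\neq y$, let $F_j$ be the logarithm of the norm of
$$\lambda_{x,0}\wedge\dots\wedge\lambda_{x,j-1}\wedge\lambda_{y,0}\wedge\dots\wedge\lambda_{y,N-j-1}.$$
Then $F_0=F_N=0$, and $F_{j+1}-F_j=a_x(n)-a_y(n)$ for $n=j1_x+(N-1-j)1_y$. So (4.3) gives
$$F_j=\sum_{i<j}\tau_x^i\tau_y^{N-1-i}(Y_x-Y_y)+\frac{j(N-j)}N\,d(x,y),\tag{4.5}$$
where $d(x,y)=\frac12h(x,x)+\frac12h(y,y)-h(x,y)=\log|x-y|+O(1)$. The case $j=N$ shows that
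$$\sum_{i<N}(\tau_x\tau_y^{-1})^i(Y_x-Y_y)=0.\tag{4.6}$$

Let $m_j$ be the modulus of the determinant formed by the first $j$ rows of $Q_x$ and the first $N-j$ rows of $Q_y$. It is the modulus of the upper right $j\times j$ minor of $Q_xQ_y^{-1}$. Tensoring the two row spaces with $K_x$ and $K_y$ multiplies the cosines of their principal angles by $|K_yK_x^*|\le1$. Hence
$$F_j\ge\log m_j.\tag{4.7}$$

**𝒫5. Overlaps.** For any two sites, possibly equal, set
$$\delta(x,y)=a_x(0)-a_x(1_y)=\frac1Nh(x,y)+(1-\tau_y)Y_x.\tag{4.8}$$
Its average over the powers of $\tau_y$ is $h(x,y)/N$.

**Lemma 4.3.** *For distinct sites $x,y,z$, we have $\delta(x,y)=\delta(y,x)\in[0,h(x,y)]$ and*
$$\delta(x,z)\ge\min\big(\delta(x,y),\delta(y,z)\big)-\log2,\tag{4.9}$$
$$\delta(x,x)\ge\delta(x,y)-\eta_x-\tau_y\eta_x.\tag{4.10}$$

*Proof.* The number $e^{-\delta(x,y)}$ is the sine of the angle between $\lambda_{x,0}$ and $\lambda_{y,0}$, and this sine is a metric on lines. That gives symmetry, positivity and (4.9). The upper bound follows from positivity and the value of the average.

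The restriction of $Q_xK_x$ to the hyperplane $\mathcal H_{1_y}$ has norm $\exp(a_x(1_y)+\tau_y\eta_x)$, and this is at least $\sigma_2(Q_x)$. On the other hand, $e^{a_x(1_x)}=w_2/w_1\le e^{\eta_x}\sigma_2(Q_x)$. This gives (4.10). ∎

### 4.3. An a priori bound

**Lemma 4.4.** *Under $\mathbb P_{\mathcal S}$, we have $\|\eta_x\|_3\le C$ and $\|Y_x-Y_y\|_3\le C\log|x-y|$. If four sites lie in a set of diameter $\rho\ge3$, then $\|\delta(x,y)-\delta(x',y')\|_3\le C\log\rho$.*

*Proof.* Under $\mathbb P$, given $E$, the matrices $Q_x$ and $Q_y$ are multiplied on the left by independent Haar unitaries. Moreover $\|Q_xQ_y^{-1}\|\ge1$. So $e^{-\eta_x}$ is bounded below by the modulus of a coordinate of a uniform unit vector, and $m_1$ by a product of two such variables. Thus $\eta_x$ and $(\log m_1)^-$ have bounded moments given $E$.

These bounds persist under $\mathbb P_{\mathcal S}$. Indeed $\varrho_x$ and $\varrho_y$ are bounded, while the other weights have product of mean one and do not involve $e_x$ or $e_y$.

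By (4.5) and (4.7) with $j=1$, the negative part of $Y_x-Y_y$ has norm at most $C\log|x-y|$. Now apply (4.2) and (4.6). The last bound follows from the symmetry of $\delta$ and the identity
$$\delta(x,y)-\delta(x',y)=\frac{h(x,y)-h(x',y)}N+(1-\tau_y)(Y_x-Y_{x'}).\qquad∎$$

## 5. Monotonicity of the overlaps

**Proposition 5.1.** *Let $\mathcal S\subset D_{R/2}$ lie on a line. Let $w,w',w''\in\mathcal S$ with $w''\ne w$ and $|w-w'|\le|w-w''|=\rho$. Then, under $\mathbb P_{\mathcal S}$,*
$$\big\|(\delta(w,w'')-\delta(w,w'))^+\big\|_2\le C(\log\rho)^{1-c_1},\qquad c_1=\frac1{800N}.$$

By (4.10) and Lemma 4.4, we may assume that the three sites are distinct and that $\rho$ is large. We shall add many sites at scale $\rho$, find two of them which have nearly the same overlaps, and apply (4.9). Put
$$\ell=\log\rho,\qquad m=\lfloor\sqrt\ell\rfloor,\qquad m'=\lfloor\sqrt m\rfloor,\qquad \epsilon=m^{-1/(100N)},$$
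and write $\mathcal W=\{w,w',w''\}$ and $\delta_0=\delta(w,w'')$.

Take a segment of length $\rho/10$, parallel to the line, at distance $\rho/10$ from it and within $\rho/5$ of $w$. Cut it into $2m$ equal intervals. Let $\mathcal C$ consist of one point in every second interval. For $z\in\mathcal C$ and any other $v\in\mathcal C\cup\mathcal W$,
$$h(z,v)=h(w,w'')+O(\log m).\tag{5.1}$$
Until 𝒫9 we work under $\mathbb P_{\mathcal S\cup\mathcal C}$.

**𝒫6. Averaging over a few sites.** For $\mathcal K\subset\mathcal C$ of size $m'$, let $\langle\cdot\rangle$ denote the average over the group $\mathbb G=(\mathbb Z/N)^{\mathcal K\cup\mathcal W}$. By (4.8), $\langle\delta(z,v)\rangle=h(z,v)/N$ whenever $v\in\mathcal W$. For distinct $z,z'\in\mathcal C\setminus\mathcal K$, set
$$b(z,z')=\Big|\langle\delta(z,z')\rangle-\frac{h(z,z')}N\Big|=\big|\langle(1-\tau_{z'})(Y_z-Y_w)\rangle\big|.$$
The second equality holds because $(1-\tau_{z'})Y_w=\delta(z',w)-h(z',w)/N$ has zero average.

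Decompose $Y_z-Y_w$ into joint eigenvectors of all the $\tau$'s. A character contributes to $b(z,z')$ only if it is trivial on $\mathcal K$ and non-trivial at $z'$. Given $z$, choose $\mathcal K$ and $z'$ uniformly at random. By exchangeability, this event has probability at most $1/(m'+1)$. By Lemma 4.4 we can therefore fix $\mathcal K$ so that
$$\frac1{m^2}\sum_{z\ne z'}\mathbb E\,b(z,z')\le \frac{C\ell}{\sqrt{m'}}.\tag{5.2}$$

**𝒫7. There are few types of sites.** Let $\varphi$ be the truncation of a real number to $[-\ell/\epsilon,\ell/\epsilon]$. For $z\in\mathcal C\setminus\mathcal K$, $v\in\mathcal W$ and $n\in\mathbb G$, put
$$\psi_z(v,n)=\varphi\big(\delta(z,v)(n)-\delta_0(n)\big).$$

**Lemma 5.2.** *For every realization, after discarding at most $\epsilon m$ sites, we can partition $\mathcal C\setminus\mathcal K$ into at most $\Pi=C\epsilon^{-8N}$ classes with the following property. If $z,z'$ are in the same class and $v\in\mathcal W$, then $\langle|\psi_z(v,\cdot)-\psi_{z'}(v,\cdot)|\rangle\le4\epsilon\ell$.*

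*Proof.* For each pair $z,z'$, consider the set of $n$ with $\max_v|\psi_z(v,n)-\psi_{z'}(v,n)|>2\epsilon\ell$. Put $q=\lceil\epsilon^{-3}\rceil$. Since $m^2(1-\epsilon^2)^q<1$, a random choice shows that some $n_1,\dots,n_q\in\mathbb G$ meet every such set of density greater than $\epsilon^2$. It thus suffices to find classes within which the values $\psi_z(v,n_i)$ vary by at most $2\epsilon\ell$.

Represent the $n_i$ by integers in $[0,N)$. With $\gamma_z$ the first row of $Q_z$,
$$\delta(z,v)(n_i)=\log|\gamma_zB_{n_i}(z)|-\log|\gamma_zB_{n_i+1_v}(z)|.\tag{5.3}$$
Juxtapose the $4q$ matrices $B_{n_i}$ and $B_{n_i+1_v}$. Call the columns of the resulting matrix $\mathbf b_\alpha(z)$, and its $N\times N$ minors $p_I(z)$. Each $p_I$ is a polynomial of degree $O(m')$, divided by $O(m')$ factors $R^2-\bar yz$.

Discard the sites at distance less than $\rho/(40m)$ from a zero of a minor that does not vanish identically. Each zero removes at most one site, so at most $Cm'q^N\le\epsilon m$ sites are discarded. Between two remaining sites, the distance to any zero changes by a factor at most $Cm$. Hence
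$$\log|p_I(z)|=\pi_I+O(m'\log m)=\pi_I+O(m),$$
where $\pi_I\in[-\infty,\infty)$ does not depend on $z$.

Fix a remaining site $z$ and put $x_\alpha=|\gamma_z\mathbf b_\alpha(z)|$. After an arbitrarily small perturbation of $\gamma_z$, all $x_\alpha$ are positive. Choose $I$ to maximize $|p_I(z)|/\prod_{\alpha\in I}x_\alpha$. By Cramer's rule, for any column $\beta$,
$$x_\beta\le\sum_{\alpha\in I}x_\alpha\frac{|p_{I-\alpha+\beta}(z)|}{|p_I(z)|}.$$
By maximality, each term on the right is at most $x_\beta$. Therefore, with $\xi=(\log x_\alpha)_{\alpha\in I}\in\mathbb R^N$,
$$\log x_\beta=\max_{\alpha\in I}\big(\xi_\alpha+\pi_{I-\alpha+\beta}-\pi_I\big)+O(m).$$

So, up to $O(m)$, the quantity (5.3) is a difference of two functions of the form $\max_\alpha(\xi_\alpha+\text{const})$. The constants depend on $I,i,v$, but not otherwise on $z$. Subtract $\delta_0(n_i)$, and compare the result with the $O(\epsilon^{-2})$ multiples of $\epsilon\ell$ in the range of $\varphi$. All these comparisons are decided by the position of $\xi$ relative to $O(q\epsilon^{-2})$ hyperplanes, which cut $\mathbb R^N$ into $O((q\epsilon^{-2})^N)$ faces.

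Classify the sites by $I$ and by the face containing $\xi$. There are $O(q^N)$ choices of $I$, and hence $O(\epsilon^{-8N})$ classes. Within a class, the values $\psi_z(v,n_i)$ vary by at most $\epsilon\ell+O(m)\le2\epsilon\ell$. ∎

**𝒫8. Comparing overlaps.** The classes with at least $\epsilon m/\Pi$ elements cover at least half of $\mathcal C$. Given the realization, choose $z$ uniformly in their union, and $z'$ uniformly among the other elements of its class.

Each of $z,z'$ takes any given value with probability at most $2/m$. The pair does so with probability at most $C\Pi/(\epsilon m^2)$. By (5.2) and our choice of $\epsilon$,
$$\mathbb E\,b(z,z')\le \frac{C\Pi\ell}{\epsilon\sqrt{m'}}\le C\epsilon\ell.\tag{5.4}$$

Write $F\lesssim F'$ if $\mathbb E\langle(F-F')^+\rangle\le C\epsilon\ell$, and $F\approx F'$ if the reverse relation holds too. The sites $z,z'$ are held fixed in the average $\langle\cdot\rangle$. Since $|F-F'|=2(F-F')^+-(F-F')$,
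$$F\lesssim F'\ \text{ and }\ \mathbb E|\langle F-F'\rangle|\le C\epsilon\ell\quad\Longrightarrow\quad F\approx F'.\tag{5.5}$$

We have $|t-\varphi(t)|\le\epsilon t^2/\ell$, so Lemmas 4.4 and 5.2 give $\delta(z,v)\approx\delta(z',v)$ for $v\in\mathcal W$. By (4.9), $\delta(z,v)\lesssim\delta(z,z')$. The averages of the two sides agree by (5.1) and (5.4). So (5.5) gives
$$\delta(z,v)\approx\delta(z,z')\qquad\text{for all }v\in\mathcal W.$$

Applying (4.9) with $z$ as the middle point, we get $\delta(z,z')\lesssim\delta(w,w')$ and $\delta(z,z')\lesssim\delta_0$. By (5.5) again, $\delta_0\approx\delta(z,z')$. Therefore $\delta_0\lesssim\delta(w,w')$. Neither side depends on $z$ or $z'$, and the law is $\mathbb G$-invariant. So
$$\mathbb E_{\mathcal S\cup\mathcal C}\big(\delta_0-\delta(w,w')\big)^+\le C\epsilon\ell.\tag{5.6}$$

**𝒫9. Removing the auxiliary sites.** In each of the $m$ intervals, place $\nu\ge\rho/(Cm)$ candidate points at mutual distance at least $3$. Choose the points of $\mathcal C$ uniformly among them.

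The average of $\mathbb P_{\mathcal S\cup\mathcal C}$ over this choice is $\bar\varrho\,\mathbb P_{\mathcal S}$. Here $\bar\varrho$ is a product of $m$ independent averages, each of $\nu$ independent bounded variables of mean one. It is independent of the weights at $\mathcal S$. Thus
$$\mathbb E_{\mathcal S}(\bar\varrho-1)^2\le(1+C/\nu)^m-1\le Cm^2/\rho.$$
By Cauchy–Schwarz and Lemma 4.4, the bound (5.6) also holds under $\mathbb P_{\mathcal S}$. Interpolating with the $L^3$ bound of Lemma 4.4 gives $C\epsilon^{1/4}\ell$ in $L^2$. This proves Proposition 5.1. ∎

## 6. The large-area limit

### 6.1. Concentration

**Proposition 6.1.** *For $x,y\in D_{R/2}$ with $r=|x-y|\ge3$,*
$$\mathbb E_{\{x,y\}}|Y_x-Y_y|\le C(\log r)^{1-c_1/2}.$$

*Proof.* We may assume that $r$ is large. Put $\ell=\log r$, $J=\lfloor\ell^{c_1}\rfloor$ and $\Delta=Y_x-Y_y$. Choose sites $x=z_0,z_1,\dots,z_{2J}=y$ in this order on $[x,y]$. We take $z_J$ in the middle third, and require
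$$|z_i-x|,\ |z_{2J-i}-y|\in[r^{i/J},2r^{i/J}]\qquad(0<i<J).$$
Reweight at all these sites. For $z=z_i$ and $z'=z_{i+1}$, formula (4.8) gives
$$\tau_z\Delta-\tau_{z'}\Delta=\frac{h(x,z)-h(x,z')+h(y,z')-h(y,z)}N+\big[\delta(x,z')-\delta(x,z)\big]+\big[\delta(y,z)-\delta(y,z')\big].$$
The first term is $O(\ell/J)$ by (4.1). The positive parts of the two brackets are $O(\ell^{1-c_1})$ in $L^2$ by Proposition 5.1. With $\tau^{(i)}=\tau_{z_i}\tau_{z_{i+1}}^{-1}$, the observation (4.2) yields
$$\|\tau^{(i)}\Delta-\Delta\|_2\le C\ell/J.$$

Decompose $\Delta$ into joint eigenvectors. By (4.6), every character that occurs is non-trivial on $\tau_x\tau_y^{-1}=\prod_i\tau^{(i)}$. It is therefore non-trivial on some $\tau^{(i)}$. Its value there is an $N$-th root of unity, at distance at least $2\sin(\pi/N)$ from $1$. Consequently
$$\|\Delta\|_2^2\le C\sum_i\|\tau^{(i)}\Delta-\Delta\|_2^2\le C\ell^2/J.$$

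We remove the intermediate sites as in 𝒫9. Each has at least $r^{1/J}/C$ candidate positions, so $\mathbb E(\bar\varrho-1)^2\le CJr^{-1/J}$, which is negligible. ∎

### 6.2. Identification of the exponents

We use three elementary facts.

* The density $\varrho_x\varrho_y$ is bounded and positive, and has a fixed law. So a sequence of events has probability tending to zero under $\mathbb P$ if and only if it does under $\mathbb P_{\{x,y\}}$.
* The Gram matrix of $g_R$ at $x$ is $Q_x^*H_x(x)Q_x$, and $H_x(x)$ has a fixed law. So the singular values of $g_R(x)$ and $Q_x$ differ by factors whose logarithms are tight. The same holds for $g_R(x)g_R(y)^{-1}$ and $Q_xQ_y^{-1}$.
* Under $\mathbb P$, the variables
$$\log\frac{w_j}{\|\wedge^jQ_x\|},\qquad\log\frac{m_j}{\|\wedge^j(Q_xQ_y^{-1})\|}$$
are tight. Given $E$, each is obtained by applying Haar unitaries to an operator of norm one. The resulting function of the unitaries is almost surely non-zero, by analyticity and irreducibility of $\wedge^j\mathbb C^N$. Uniformity follows by compactness.

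Below, $o_{\mathbb P}$ refers to convergence in probability. Note that $c<c_1/2$.

*Proof of Theorem 2.2.* Choose $y\in D_{R/2}$ with $|x-y|=R/4$, so that $h(x,y)=O(1)$. By (4.8) and Lemma 4.3, $\tau_x^iY_y-Y_y=O(1)$ for $i<N$. With (4.4), this gives
$$Y_x=\frac1N\sum_{i<N}(1-\tau_x^i)(Y_x-Y_y)+O(1).$$
By Proposition 6.1 and invariance,
$$\tau_x^iY_x=o_{\mathbb P}\big((\log R)^{1-c}\big)\qquad(0\le i<N).\tag{6.1}$$
Then (4.4) gives
$$\log\|\wedge^jg_R(x)\|=\frac{j(N-j)}{2N}\log R+o_{\mathbb P}\big((\log R)^{1-c}\big).$$
Take differences in $j$. ∎

*Proof of Theorem 2.3.* By (4.5) and Proposition 6.1,
$$F_j=\frac{j(N-j)}N\log r+o_{\mathbb P}\big((\log r)^{1-c}\big).\tag{6.2}$$
It remains to reverse (4.7). Since $R\ge r^{1+a}$, we have $h(x,y)\ge\frac a{1+a}\log R-O(1)$. By (4.8), (6.1) and invariance, $\delta(x,y)(n)\to\infty$ in probability for each $n$.

Let $\mathcal F_j$ be the span of the $N$ functionals defining $F_j$. The spaces $\mathcal F_j$ and $\mathcal F_{j+1}$ share a hyperplane. The sine of their remaining principal angle is $e^{-\delta(x,y)(n)}$, where $n=j1_x+(N-1-j)1_y$. So the orthogonal projection from $\mathcal F_j$ to $\mathcal F_N$ multiplies volumes by $1-o_{\mathbb P}(1)$.

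Now $\mathcal F_N$ is spanned by the rows of $K_x$. The projection fixes each $\lambda_{x,i}$. It sends $\lambda_{y,i}$ to the corresponding row of $Q_yK_x$, multiplied by the scalar $K_yK_x^*$. The projected volume is therefore at most $m_j$. With (4.7), we get $\log m_j=F_j+o_{\mathbb P}(1)$, and (6.2) gives
$$\log\big\|\wedge^j\big(g_R(x)g_R(y)^{-1}\big)\big\|=\frac{j(N-j)}N\log r+o_{\mathbb P}\big((\log r)^{1-c}\big).$$
Take differences in $j$ and divide by $\pi|x-y|$. The exponent is $\frac{N+1-2j}N-1=-\frac{2j-1}N$. ∎

## Appendix A. Construction of the random connection

We prove Proposition 3.1.

**𝒫10. The Gaussian terms.** The Fourier modes of $e^{-t}Z_t$ are independent stationary Ornstein–Uhlenbeck processes. Their rates are $1+|n|$ and their variances are proportional to $(1+|n|)^{-1}$.

The mean of $[Z^\varepsilon_+,Z^\varepsilon_-]$ is traceless and conjugation invariant, hence zero. No renormalization is therefore needed. After multiplication by $e^{-2t}$, the $n$-th Fourier coefficient of this commutator has variance at most
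$$C\sum_p\frac1{(1+|p|)(1+|n-p|)}\le \frac{C\log(2+|n|)}{1+|n|}.$$
A time increment gains a factor $\big((1+|p|+|n-p|)|t-t'|\big)^{\kappa/2}$ in each term.

By hypercontractivity and Kolmogorov's criterion, $Z^\varepsilon$ and $[Z^\varepsilon_+,Z^\varepsilon_-]$ converge in $C([a,a+1];C^{-\kappa})$, with all moments. Their norms there have moments $O(e^a)$ and $O(e^{2a})$. So they also converge with the weight $e^{-t/2}$ near $-\infty$.

**𝒫11. The remainder.** Let $\chi$ be either zero, or $\chi(t)=|t|^{-1}\mathbf 1_{[-1,0)}(t)$; in the second case we work on $t<0$. Consider
$$\partial_tv+\Lambda v+\chi v=-\mathcal N,\qquad \mathcal N=[Z_+,Z_-]+[Z_+,v_-]+[v_+,Z_-]+[v_+,v_-].\tag{A.1}$$
If $K$ bounds the $C^{-\kappa}$ norms of the two Gaussian terms, the usual product estimates give
$$\|\mathcal N\|_{H^{-2\kappa}}\le CK(1+\|v\|_{H^{2\kappa}})+C\|v\|_{L^2}\|v\|_{H^{3/4}}.\tag{A.2}$$
The operator $e^{-t\Lambda}$ maps $H^{-2\kappa}$ to $H^{3/4}$ with norm $O(1+t^{-3/4-2\kappa})$, which is locally integrable. The damping $\chi$ only decreases this norm.

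A contraction argument gives a unique solution with $\|v_t\|_{H^{3/4}}=O(e^{t/2})$ near $-\infty$. It continues as long as this norm is finite, and depends continuously on the Gaussian terms.

We have $\mathrm{Tr}\big(v[v_+,v_-]\big)=0$ pointwise. Since $2\kappa<1/2$, interpolation gives, on bounded time intervals,
$$\tfrac12\partial_t\|v\|_{L^2}^2+\|\Lambda^{1/2}v\|_{L^2}^2\le CK(1+\|v\|^2_{H^{2\kappa}})\le\tfrac12\|\Lambda^{1/2}v\|_{L^2}^2+C_K(1+\|v\|_{L^2}^2).$$
So $\|v\|_{L^2}$ stays bounded. Then (A.2) is linear in $\|v\|_{H^{3/4}}$, and the singular Gronwall lemma bounds this norm too. Taking $\chi=0$ proves (1), since the construction commutes with constant conjugations.

**𝒫12. Line integrals.** The contribution of $v$ to (2.2) is continuous. The covariances of the contribution of $Z$ are combinations of the series
$$e^{t+t'}\sum_{n\ge0}\frac{e^{-(n+1)|t-t'|}e^{\pm in(\theta-\theta')}}{n+1}$$
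and of their first terms. Away from $o$, they are locally $O(1+\log^+|z-z'|^{-1})$. Its integral along a bi-Lipschitz arc of length $l$ therefore has variance $O(l^2\log(2+1/l))$.

By (3.1), the exterior derivative of this Gaussian form is a white noise. So its integral along a simple loop has variance bounded by a constant times the enclosed area. Both bounds are uniform in $\varepsilon$. They are the estimates used for the free field in [CCHS].

Interpolating between them and applying Kolmogorov's criterion bounds the primitives along coordinate lines in $C^{7/8}$, with Hölder dependence on the line. Each integral converges in $L^2$ as $\varepsilon\to0$, so the primitives converge in $C^{3/4}$.

The same two bounds apply to staircases approximating a segment, once it is cut into pieces on which $t$ and $\theta$ are monotone. Continuity of Young differential equations gives (2).

**𝒫13. Equivalence of laws.** Take $\chi=|t|^{-1}\mathbf 1_{[-1,0)}$. Suppose that $\partial_t\tilde v+\Lambda\tilde v+\chi\tilde v$ is bounded in $H^{-2\kappa}$ on $[-1,0)$, and that $\tilde v_{-1}\in L^2$. Then
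$$\|\tilde v_t\|_{L^2}\le C|t|\Big(1+\int_{-1}^t(t-s)^{-2\kappa}\frac{ds}{|s|}\Big)\le C|t|^{1-2\kappa}.$$
Thus $\tilde v_0=0$ and $\int\|\chi\tilde v\|^2_{L^2}\,dt<\infty$. When $\tilde v$ is adapted, Girsanov's theorem shows that the laws of $W\pm\int e^{-t}\chi\tilde v\,dt$ are absolutely continuous with respect to that of $W$.

First let $\tilde v$ solve (A.1) with this damping. Then $Z+\tilde v$ solves (2.1) with noise $W-\int e^{-t}\chi\tilde v\,dt$. Indeed, this shift changes $Z$ by a function continuous in $H^{3/4}$, and changes $[Z_+,Z_-]$ by the corresponding classical products, so uniqueness in 𝒫11 applies. At time $0$ this solution equals $Z_0$. Hence the law of $Z_0$ is absolutely continuous with respect to $\mu$.

Next let $\tilde v$ solve the linear equation $\partial_t\tilde v+\Lambda\tilde v+\chi\tilde v=-[M_+,M_-]$, where $M$ is the solution of (2.1). Then $M-\tilde v$ solves the linear equation for $Z$ with noise $W+\int e^{-t}\chi\tilde v\,dt$, and equals $M_0$ at time $0$. This gives the converse and proves (3). ∎

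## Appendix B. Symbolic index

| Symbol | Meaning | Where |
|---|---|---|
| $M$, $Z$ | Solution of (2.1) and its Gaussian part | §2.1, §3 |
| $g_R$, $S_R$ | Wiener–Hopf frame of $D_R$, propagator | §2.2, §2.3 |
| $e_x$, $H_x$ | Local Wiener–Hopf frame, its Gram matrix | 𝒫2 |
| $\varrho_x$, $\mathbb P_{\mathcal S}$ | Local weight, reweighted measure | §4.1 |
| $Q_x(n)$, $\tau_x$ | Normalized transition matrix, Hecke shift | 𝒫3 |
| $Y_x$, $\delta(x,y)$ | Centred logarithmic norm, overlap | §4.2 |
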